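\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\calL}{\mathcal L}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Ground states of short range pair potentials in two dimensions:
crystallization in stiff wells, round polycrystals in flat wells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ particles in the plane with a short range pair interaction. If the potential well lies above a sufficiently steep parabola, we prove that for every $N$ all ground states are subsets of the triangular lattice. This covers smooth potentials, and yields the hexagonal Wulff shape without assuming crystallization. We also show that narrowness of the well cannot replace stiffness: there are explicit potentials with a unique minimum and an arbitrarily narrow well whose ground states converge to a disc. The first result rests on a version of Harborth's inequality with quadratic error, the second on a construction of grain boundaries of negligible energy.
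\end{abstract}

\section{Introduction}

Is a finite cluster of atoms at zero temperature a piece of a perfect lattice, and what is its shape? For pair interactions in the plane, complete answers have been available only when a hard wall sits exactly at the preferred interatomic distance. In this paper we consider bonds which can be both stretched and compressed. The answers turn out to depend on the stiffness of the well, and not just on its width.

The energy of a configuration $X=\{x_1,\dots,x_N\}\subset\R^2=\C$ is
\[
 E(X)=\sum_{i\ne j}V(|x_i-x_j|),
\]
where $V$ has minimum value $V(1)=-1$. One says that $E$ has \emph{crystallized ground states} if, for every $N$, minimizers exist and each is congruent to a subset of $\calL=\Z+e^{i\pi/3}\Z$. The overall shape is described by the measures
\[
 \mu_N=\frac1N\sum_{i=1}^N\delta_{x_i/\sqrt N}.
\]
Au Yeung, Friesecke and Schmidt \cite{AFS} considered short range potentials satisfying hypotheses (H1)--(H3), which we recall in Section 2. \emph{Assuming} crystallized ground states, they proved that along minimizers, up to rigid motions, $\mu_N$ converges weak* to $\frac2{\sqrt3}\chi_H$, where $H$ is the regular hexagon of area $\sqrt3/2$. They expected crystallization to hold whenever the well is deep and narrow enough.

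Crystallization is known for the sticky disc, $V=+\infty$ on $[0,1)$ and $V=0$ on $(1,\infty)$, by work of Harborth \cite{Har} and Heitmann and Radin \cite{HR}. Radin \cite{Rad} and Del Nin and De Luca \cite{DD} extended it to potentials which are infinite on $[0,1)$ and rise linearly from $r=1$. De Luca and Friesecke \cite{DF} explain why these arguments break down for soft short range potentials, and record that case as open. Theil's theorem \cite{Th} admits smooth potentials, but for free clusters it determines only the limiting energy per particle. The finer results on shapes and polycrystals in \cite{Sch,DPS,DNP,FKS,KZ} concern rigid interactions.

Our first theorem removes the crystallization assumption for all stiff wells. Put
\[
 b_N=\lfloor 3N-\sqrt{12N-3}\rfloor .
\]

\begin{theorem}[Crystallization and Wulff shape for stiff wells]\label{T1}
There is an absolute constant $K$ with the following property. Suppose that $V(1)=-1$, that $V(r)=0$ for $r\ge\sqrt3$, and that
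\begin{equation}\label{stiff}
 V(r)\ge\begin{cases}-1+K(r-1)^2,& r\le1,\\ \min\{0,\,-1+K(r-1)^2\},& r\ge1.\end{cases}
\end{equation}
Then for every $N$ we have $\min E=-2b_N$, and the minimizers are exactly those of the sticky disc. In particular $E$ has crystallized ground states, and along minimizers, up to rigid motions, $\mu_N$ converges weak* to $\frac2{\sqrt3}\chi_H$.
\end{theorem}

No hard core, convexity or monotonicity is required, and $V$ may be smooth. If a lower semicontinuous $V$ satisfies (H1), (H2) and has a nondegenerate minimum, then its narrowed versions $V(1+(r-1)/\sigma)$, with $V=+\infty$ on negative arguments, satisfy \eqref{stiff} for all small $\sigma$. The $N^{3/4}$ law for the deviation from the hexagon \cite{Sch,DPS} carries over, since the minimizers are the same.

It is natural to ask whether (H1)--(H3) alone suffice, at least for a narrow well. They do not, for either the lattice or the hexagon. Let
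\[
 \gamma=(2\sqrt3\,\pi)^{1/2}=3.298\ldots
\]
be the perimeter of the disc $D$ of area $\sqrt3/2$. The perimeter of $H$ is $\sqrt{12}=3.464\ldots$

\begin{theorem}[Flat wells]\label{T2}
Let $V$ be lower semicontinuous and satisfy {\rm(H1)--(H3)}, with range $\beta$.

{\rm(i)} Suppose that for some $c>0$ and all $r<1$ close to $1$ we have $V(r)\le-1+\exp(-c(1-r)^{-3})$, and that $V(r)\ge r-2$ on $[1,\beta]$. Then
\[
 \min E=-6N+2\gamma\sqrt N+o(\sqrt N),
\]
and along minimizers, up to translations, $\mu_N$ converges weak* to $\frac2{\sqrt3}\chi_D$.

{\rm(ii)} For every $\eta>0$ there is $\omega>0$, independent of $V$, such that the following holds if $\beta\le1.04$ and $V\le-1+\omega$ on $[1-\eta,1+\eta]$. For all large $N$, no minimizer is congruent to a subset of $\calL$. Along no sequence of minimizers does $\mu_N$ converge to $\frac2{\sqrt3}\chi_H$.
\end{theorem}

An example for (i) is $V(r)=-1+\exp(-(1-r)^{-3})$ on $[\alpha,1)$ and $V(r)=-1+\frac{r-1}{\beta-1}$ on $[1,\beta]$, with $\alpha<1<\beta$ arbitrarily close to $1$. Part (ii) applies to the harmonic well $-1+k(r-1)^2$ on $[1-\eta,1+\eta]$ when $\eta\le0.04$ and $k$ is small. So $K$ in Theorem \ref{T1} cannot be replaced by an arbitrary positive curvature at the minimum, however narrow the well.

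Behind these theorems lie two facts about nearly minimal distances.

\begin{theorem}[Nearly minimal distances]\label{T3}
{\rm(i)} There are $\varepsilon_0,C_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and any $N$ points with mutual distances at least $1-\varepsilon$, the number $b$ of pairs at distance at most $1+\varepsilon$ satisfies
\[
 b\le b_N+C_0S,\qquad S=\sum_{\text{these pairs}}(|x-y|-1)^2 .
\]

{\rm(ii)} Let $1<\lambda<\sqrt2$. Among $N$ points with mutual distances at least $1$, the largest possible number of pairs at distance at most $\lambda$ is
\[
 3N-(\gamma/\lambda+o(1))\sqrt N .
\]
\end{theorem}

For $\lambda=1$ the maximum is $b_N$, so the coefficient of $\sqrt N$ is discontinuous at $\lambda=1$.

We do not compute $K$, so Theorem \ref{T1} does not contain the full explicit range of affine wells in \cite{DD}. We also leave open the case of steep wells with a degenerate minimum of finite order, such as $-1+K(r-1)^4$.

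Sections 3 and 4 prove Theorems \ref{T3}(i) and \ref{T1}. Sections 5 and 6 prove the remaining statements and are independent of Sections 3 and 4.

\section{Atomistic energy and bond graph}

The hypotheses of \cite{AFS} are as follows.
\begin{itemize}
\item[(H1)] $V(1)=-1<V(r)$ for $r\ne1$.
\item[(H2)] For some $0<\alpha\le1\le\beta$, $V$ is $+\infty$ on $[0,\alpha)$, continuous on $(\alpha,\beta)$, and $0$ on $(\beta,\infty)$.
\item[(H3)] If all mutual distances are at least $\alpha$, no particle has more than six others within distance $\beta$.
\end{itemize}
A centred regular heptagon shows that (H3) implies $\beta<1.16\,\alpha$. Lower semicontinuity of $V$ ensures that minimizers exist.

We use the theorem of Harborth, Heitmann and Radin \cite{Har,HR}: among $N$ points with mutual distances at least $1$, the maximal number of unit distances is $b_N$, and every maximizer is congruent to a subset of $\calL$. Placing two maximizers far apart shows that $b_N+b_{N'}\le b_{N+N'}$.

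Suppose that all distances in $X$ are at least $a$, and call the pairs at distance at most $a'$ \emph{bonds}, where $a'<\sqrt2\,a$. Bonds do not cross, since a convex quadrilateral with sides at least $a$ has a diagonal at least $\sqrt2\,a$. A cycle of three bonds encloses no particle. The face it bounds is called a \emph{triangle}.

For a plane graph with $N$ vertices and $b$ edges put $Q=3N-b$. If the graph is connected, Euler's formula gives
\begin{equation}\label{euler}
 Q=P+\sum_f(|f|-3)+3
\end{equation}
(compare \cite{DF}). Here $f$ runs over the bounded faces, $|f|$ is the length of the boundary walk of $f$, and $P$ is that of the outer face.

Let $U$ be the union of the closed triangles, and $\Omega\supset U$ the union of the closed bounded faces of all components. Applying Euler's formula and \eqref{euler} to each component, we find:
\begin{equation}\label{counts}
\begin{gathered}
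 \text{there are at least $2N-2Q$ triangles;}\\
 \text{all but $4Q$ particles are surrounded by triangles;}\\
 \partial\Omega\text{ is covered by at most $Q$ bonds.}
\end{gathered}
\end{equation}
Under (H1)--(H3), with $(a,a')=(\alpha,\beta)$, a configuration of finite energy satisfies
\begin{equation}\label{split}
 \tfrac12E=-3N+Q+W,\qquad W=\sum_{\text{bonds}}\bigl(V(|x-y|)+1\bigr)\ge0 .
\end{equation}
In Sections 3--5, $C$ and $c$ denote positive absolute constants which may change from line to line.

\section{Counting the bonds of a strained configuration}

In this section $(a,a')=(1-\varepsilon,1+\varepsilon)$, where $\varepsilon$ is below a small absolute constant. The bond graph $G$ is assumed connected, with $N\ge2$. Angles are measured in units of $\pi/3$ unless they are written in terms of $\pi$.

\begin{proposition}\label{P1}
Let $F$ be the sum of $|f|$ over the bounded faces which are not triangles. Then
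\[
 Q\ge\sqrt{12N-3}+\frac F{500}-C\sqrt{FS}.
\]
\end{proposition}

Harborth's proof removes boundary layers one at a time, and uses that all angles are at least $1$. This fails for strained triangles. We therefore replace the angles by integers, which creates curvature at the defects. The effect of this curvature will be bounded by $C\sqrt{FS}$, while the defects leave room for $F/500$ extra edges.

A \emph{labelling} of a connected plane multigraph, with loops allowed, assigns a positive integer to each corner of each bounded face, so that the labels of $f$ sum to $3(|f|-2)$. This forces $|f|\ge3$. At an \emph{interior} vertex $v$, meaning one not on the outer face, let $\kappa(v)$ be $6$ minus the sum of the labels at $v$. Put
\[
 \Lambda=\max_u\sum_{v\text{ interior}}\kappa(v)u(v),
\]
where $u$ runs over the functions on the vertices which vanish on the outer face and change by at most $1$ along each edge.

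\begin{lemma}\label{L1}
Every labelled multigraph satisfies $Q+\Lambda\ge\sqrt{12N-3}$.
\end{lemma}

\begin{proof}
Let $G_0$ be the given graph. Obtain $G_{j+1}$ from $G_j$ by deleting the $n_j$ vertices on its outer face, and let $G_J$ be the last nonempty graph. Bounded faces of $G_j$ are faces of $G_0$, so no component of $G_j$ encloses another. By \eqref{euler}, applied to each component, $n_j\le Q(G_j)-3$ unless $G_j$ is a single vertex.

Consider a component with $n'$ outer and $n''\ge1$ interior vertices. Let $\kappa'$ be the total curvature of its interior vertices. By Euler's formula its labels sum to $6(n'+n'')-3P-6$, so those at outer vertices sum to $6n'-3P-6+\kappa'$. Labels are at least $1$, and the outer face has $P\ge n'$ corners. Hence the degrees of the outer vertices sum to at most $4n'-6+\kappa'$.

The outer boundary is connected and contains a cycle, so at least $n'$ edges have both ends on it. Thus at most $3n'-6+\kappa'$ edges are deleted, and $Q$ drops by at least $6-\kappa'$. Deleting a component without interior vertices also lowers $Q$. Therefore
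\[
 Q(G_{j+1})\le Q(G_j)-6+\sum_{v\in G_{j+1}}\kappa(v)\qquad(j<J).
\]
The function $u(v)=\#\{1\le i\le j:v\in G_i\}$ is admissible in the definition of $\Lambda$. So $Q(G_j)\le q-6j$ for $j\le J$, where $q=Q+\Lambda$.

If $G_J$ is not a single vertex, summing the bounds on $n_j$ gives
\[
 N\le(J+1)\bigl(q-3(J+1)\bigr)\le q^2/12 .
\]
Otherwise $q-6J\ge3$, and $N\le J(q-3J)+1\le(q^2+3)/12$.
\end{proof}

We now label $G$. Let $\psi(e)\in\R/\Z$ be the direction of the bond $e$. Write a corner as $c=(e,e')$, where $e'$ follows $e$ counterclockwise, and let $a(c)$ be its angle. Then $\psi(e')=\psi(e)+a(c)$ modulo $1$. Let $t$ be uniformly distributed in $[0,1)$, and write $\Ex$ for the mean over $t$.

Corners of triangles get the label $1$. Every other corner of a bounded face gets the label
\begin{equation}\label{round}
 \bigl\lfloor\{\psi(e)+t\}+a(c)\bigr\rfloor=a(c)+\{\psi(e)+t\}-\{\psi(e')+t\},
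\end{equation}
where $\{\cdot\}$ denotes the fractional part. Such a corner has $a(c)>1$, since otherwise the far ends of $e$ and $e'$ would be bonded. The fractional parts cancel around each face, so we have a labelling. Denote its data by $\kappa_t$ and $\Lambda_t$.

A vertex surrounded by triangles has degree $6$, because their angles are $1+O(\varepsilon)$. Hence $\kappa_t$ is supported on the set $Z_0$ of vertices of bounded non-triangular faces, and $\#Z_0\le F$.

\begin{lemma}\label{L2}
Let $g_t$ be the largest number of curves which can be added as edges inside bounded faces, splitting the labels at their ends, so that the result is again a labelled multigraph. Then $\Ex g_t\ge F/500$.
\end{lemma}

\begin{proof}
It suffices to treat one face $f$ with $k\ge4$ sides.

\step1 \emph{Slots.} Traverse the sides $s_i$ with $f$ on the left, and let $c_i$ be the corner between $s_i$ and $s_{i+1}$. Lift the directions of the sides to real numbers with $\varphi_{i+1}-\varphi_i=3-a(c_i)$, so that $\varphi_{i+k}=\varphi_i+6$. With $d_i=\lfloor\varphi_i+t\rfloor$, the label of $c_i$ is $d_i+3-d_{i+1}$.

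The \emph{slots} of $c_i$ are the integers strictly between $d_{i+1}$ and $d_i+3$. Order the slots along the boundary, and within a corner by decreasing value. A \emph{pair} consists of a slot $\sigma$ at $c_i$ and a slot $\sigma+3$ at $c_j$, with $i<j<i+k$.

A pair can be joined by a new edge. Split the labels so that the face containing $s_{i+1},\dots,s_j$ receives $\sigma-d_{i+1}$ at $c_i$ and $d_j-\sigma$ at $c_j$. All labels remain positive, and those of this face sum to $3(j-i-1)$, as required. The sum for the other face is then also correct, and the remaining slots keep their values. Consequently any family of pairs with distinct slots which do not interlace can be inserted.

\step2 \emph{Sharp corners.} Call a corner \emph{sharp} if its label is $1$. Let $A$ be the number of sharp corners, and $B$ the number of sides with two sharp ends.

We claim that $a(c_{i-1})+a(c_i)\ge3-C\varepsilon$. Suppose the sum is $3-\xi$ with $\xi>0$. Both angles then lie in $(1,2)$. If the three sides involved had unit length, the squared distance between the ends of the path they form would be
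\[
 1+4s^2-4s\sin\theta\le1-s,\qquad\text{where } s=\sin\tfrac{\pi\xi}6<\tfrac12,\quad \theta\in(\tfrac\pi3,\tfrac{2\pi}3).
\]
The actual ends are distinct particles, as $f$ is not a triangle. So $(1-\varepsilon)^2\le1-s+C\varepsilon$, which proves the claim.

The sum of the two labels is the sum of the two angles, rounded up or down with the correct mean. Hence $\Ex B\le C\varepsilon k$.

If $c_i$ is sharp and its neighbours are not, then the slots $d_i+1$ at $c_{i-1}$ and $d_{i+1}+2=d_i+4$ at $c_{i+1}$ form a pair. These two slots are consecutive. So such pairs do not interlace, and each shares a slot with at most two others. At least $(A-2B)/3$ of them can be inserted.

\step3 \emph{Chords.} Cut $f$ by parallel lines of spacing $3$, with uniformly random direction and offset. A side of length $l$ is crossed with probability $2l/(3\pi)$. Crossings at an angle outside $(\pi/4,3\pi/4)$ account for the fraction $1-1/\sqrt2$ of this probability. Each crossing is an end of exactly one chord of $f$. The expected number of chords with both angles in $(\pi/4,3\pi/4)$ is therefore at least
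\[
 \Bigl(\frac12-\Bigl(1-\frac1{\sqrt2}\Bigr)\Bigr)\frac{2(1-\varepsilon)k}{3\pi}\ge\frac k{25}.
\]
Fix a family of lines with at least this many such chords.

Let one of them join $s_i$ to $s_j$, with $i<j<i+k$. It cuts off a polygon whose total turning is $6$. So $\varphi_j-\varphi_i$ is the sum of the two angles of this polygon at the chord, and lies in $(3/2,9/2)$. Hence $d_j-d_i\in\{2,3,4\}$ with probability at least $1/2$. The number $M$ of chords for which this happens satisfies $\Ex M\ge k/50$.

Each side meets at most one chord, so for at least $M-2A$ of these chords neither $s_i$ nor $s_j$ has a sharp end. Then $s_i$ is flanked by the slots $d_i+1$, $d_i+2$, and $s_j$ by $d_j+1$, $d_j+2$. Among these we can choose a pair. As the chords are disjoint, the chosen pairs do not interlace, and each shares a slot with at most two others. At least $(M-2A)/3$ of them can be inserted.

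The better of the two constructions gives at least
\[
 \frac23\cdot\frac{A-2B}3+\frac13\cdot\frac{M-2A}3=\frac{M-4B}9
\]
edges. For small $\varepsilon$ the mean of this is at least $k/500$.
\end{proof}

\begin{lemma}\label{L3}
$\Ex\Lambda_t\le C\sqrt{FS}$.
\end{lemma}

\begin{proof}
Let $Z$ consist of $Z_0$ and the vertices on the outer face. Put $d(x)=\dist(x,Z)$ and $\rho=1+d$. Call a bond \emph{exposed} if it is not shared by two triangles. Exposed bonds have their ends in $Z$, and they cover $\partial U$. For a triangle $T$ with barycentre $x_T$, write $\rho_T=\rho(x_T)$. Let $S_T$ be the part of $S$ coming from bonds in the disc $B(x_T,\rho_T/2+5)$.

\step1 \emph{Curvature as a divergence.} Let $\chi$ be a real function on the bonds which vanishes on exposed bonds. For a corner $c=(e,e')$ of a triangle put
\[
 w(c)=a(c)-1+\chi(e')-\chi(e),\qquad w_t(c)=\bigl\lfloor\{\psi(e)+\chi(e)+t\}+w(c)\bigr\rfloor .
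\]
Then $\Ex|w_t(c)|=|w(c)|$. Moreover, $1+w_t(c)$ equals $a(c)$ plus the difference of the values of $\chi+\{\psi+\chi+t\}\cdot(-1)$ at $e'$ and $e$. By \eqref{round}, the same expression gives the labels of the non-triangular corners.

Summing these expressions, we see that $w_t$ has sum zero over each triangle. We also see that, at an interior vertex $v$, $\kappa_t(v)$ is the sum of $w_t$ over the triangle corners at $v$. So for any admissible $u$, and any function $\bar u$ on the vertices which agrees with $u$ on $Z$,
\begin{equation}\label{parts}
 \sum_v\kappa_t(v)u(v)=\sum_T\sum_{c\in T}w_t(c)\,\bar u(c)\le\sum_T\operatorname{osc}_T\bar u\,\sum_{c\in T}|w_t(c)| .
\end{equation}
Here $\bar u(c)$ is the value at the vertex of $c$. It remains to choose $\chi$ and $\bar u$.

\step2 \emph{Smoothing the orientation.} We construct $\chi$ such that
\begin{equation}\label{wbound}
 |w(c)|\le C\rho_T^{-2}S_T^{1/2}\qquad(c\in T).
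\end{equation}
Let $x_0\in U$ with $d(x_0)\ge19$. The disc $B(x_0,d(x_0)-3)$ is covered by triangles, six around each vertex. Being simply connected, it carries a continuous, orientation preserving map $g$ which sends each triangle affinely to a unit triangle of $\calL$. This map is unique up to symmetries of $\calL$. On each triangle, $\dist(\nabla g,SO(2))$ is at most $C$ times the largest deviation of a side length from $1$.

We use the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}: for every disc $B$ and $g\in W^{1,2}(B;\R^2)$ there is a rotation $R$ with
\[
 \|\nabla g-R\|_{L^2(B)}\le C\|\dist(\nabla g,SO(2))\|_{L^2(B)} .
\]
Let $\eta_r$ be a standard mollifier of radius $r$ and $\partial g$ the complex derivative of $g$. Put $h(x,r)=(\eta_r*\partial g)(x)$ for $1\le r\le d(x)/4$. By the estimate on $B(x,2r)$, $h$ is within $C\varepsilon$ of a unit complex number. Since the derivatives of $\eta_r$ in $x$ and $r$ have mean zero, a continuous branch $\theta$ of $-\frac3\pi\arg h$ satisfies
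\begin{equation}\label{dtheta}
 |\nabla_{x,r}\theta|\le Cr^{-2}\|\dist(\nabla g,SO(2))\|_{L^2(B(x,2r))} .
\end{equation}

Let $e=[y,z]$ be a bond with midpoint $x_e$. If $d(x_e)<20$, put $\chi(e)=0$. Otherwise let $\theta_e$ be the value of $-\frac3\pi\arg\frac{g(z)-g(y)}{z-y}$ nearest to $\theta(x_e,1)$, and put
\[
 \chi(e)=\theta(x_e,d(x_e)/4)-\theta_e .
\]
This does not depend on the choice of $g$ or of the branch. The rigidity estimate on $B(x_e,2)$ gives $|\theta_e-\theta(x_e,1)|\le C\min\{\varepsilon,S_T^{1/2}\}$ for the triangles $T$ containing $e$.

If all sides of $T$ have $d(x_e)\ge20$, then $a(c)-1=\theta_{e'}-\theta_e$ for its corners. Thus
\[
 w(c)=\theta(x_{e'},d(x_{e'})/4)-\theta(x_e,d(x_e)/4),
\]
and \eqref{wbound} follows from \eqref{dtheta}. For all other triangles $\rho_T\le C$. Then $|a(c)-1|$, $|\chi(e)|$ and $|\chi(e')|$ are each at most $CS_T^{1/2}$, so \eqref{wbound} holds again.

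\step3 \emph{Extending the test function.} Let $p(x)$ be a nearest point of $Z$ to $x$, and let $\bar u(v)$ be the mean of $u\circ p$ over $B(v,1/10)$. Then $\bar u=u$ on $Z$. If $T^+$ is the $1/10$-neighbourhood of $T$, then $\operatorname{osc}_T\bar u$ is at most $C$ times the total variation of $u\circ p$ in $T^+$.

This variation is carried by the Voronoi edges of $Z$. We claim that
\begin{equation}\label{lip}
 |u(p)-u(q)|\le C|p-q|
\end{equation}
whenever the Voronoi edge between $p,q\in Z$ contains a point $x\in T^+$. Note that a point within $1/10$ of a bond is closer to one of its ends than to any other particle.

If $x\notin\operatorname{int}U$, then $x$ is within $1/10$ of an exposed bond. This bond must be $[p,q]$, and \eqref{lip} follows.

Now let $x\in\operatorname{int}U$. The open disc $B(x,d(x))$ contains no point of $Z$. An exposed bond meeting $[x,p)$ would have $p$ as an end, and so would pass through $x$, which is impossible. The same holds for $[x,q)$. Hence no exposed bond enters the triangle $xpq$, and $[p,q]\subset U$. The piecewise affine interpolant of $u$ has bounded gradient on $U$, which gives \eqref{lip}.

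Since $u=0$ on $Z\setminus Z_0$, we conclude that
\begin{equation}\label{osc}
 \operatorname{osc}_T\bar u\le C\nu(T^+).
\end{equation}
Here $\nu$ is $|p-q|$ times length measure on those Voronoi edges for which $p$ or $q$ lies in $Z_0$. It does not depend on $u$ or $t$.

On such an edge $d\nu=2d(x)^2\,d\vartheta$, where $\vartheta$ is the polar angle at $p$ (or at $q$), in radians. The cone with apex $p$ over a piece of the edge has area equal to a quarter of its $\nu$-measure, and these cones do not overlap. Therefore
\begin{equation}\label{nu}
 \int d^{-2}\,d\nu\le4\pi F,\qquad \nu(B(y,r))\le4\pi\,(2r+d(y))^2 .
\end{equation}

\step4 By \eqref{parts}, \eqref{wbound}, \eqref{osc} and the Cauchy--Schwarz inequality,
\[
 \Ex\Lambda_t\le C\sum_T\frac{\nu(T^+)}{\rho_T^2}S_T^{1/2}
 \le C\Bigl(\sum_T\frac{\nu(T^+)}{\rho_T^2}\Bigr)^{1/2}\Bigl(\sum_T\frac{\nu(T^+)}{\rho_T^2}S_T\Bigr)^{1/2}.
\]
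The sets $T^+$ have bounded overlap, so the first sum on the right is at most $CF$ by \eqref{nu}. If a bond with midpoint $y$ contributes to $S_T$, then $\rho_T$ is comparable to $\rho(y)$ and $T^+\subset B(y,C\rho(y))$. By \eqref{nu}, this bond has total coefficient at most $C$ in the second sum. So that sum is at most $CS$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Inserting the edges of Lemma \ref{L2} lowers $Q$ by $g_t$. It does not change $\kappa_t$, and it cannot increase $\Lambda_t$. By Lemma \ref{L1}, $Q-g_t+\Lambda_t\ge\sqrt{12N-3}$. Now take the mean over $t$.
\end{proof}

\section{Proof of crystallization and emergence of the Wulff shape}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
Since $b_N$ is superadditive, we may assume that the bond graph is connected. Suppose that $m=b-b_N\ge1$. Then $F\ne0$ by Proposition \ref{P1}, so $F\ge4$. Using $C\sqrt{FS}\le F/1000+C'S$, we obtain
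\[
 b\le3N-\sqrt{12N-3}-\tfrac1{250}+C'S<b_N+1-\tfrac1{250}+C'S .
\]
Hence $C'S>m-1+\frac1{250}\ge\frac m{250}$, and we may take $C_0=250\,C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\varepsilon\le\varepsilon_0$ with $\varepsilon^{-2}>C_0$, and let $K\ge\varepsilon^{-2}$. By \eqref{stiff},
\[
 V(r)\ge\begin{cases}K\varepsilon^2-1,& r<1-\varepsilon,\\ -1+\varepsilon^{-2}(r-1)^2,&|r-1|\le\varepsilon,\\ 0,&r>1+\varepsilon.\end{cases}
\]
Let $z$ be the number of pairs in $X$ at distance less than $1-\varepsilon$. Obtain $X'$ by deleting all members of such pairs.

At most $Cz$ pairs at distance at most $1+\varepsilon$ involve a deleted particle. To see this, divide the plane into squares of side $1/2$ with occupation numbers $n_i$. Then $\sum_i\binom{n_i}2\le z$, and at most $2z$ squares contain deleted particles. The pairs in question number at most $C\sum n_i^2$, summed over the $O(z)$ squares near these, and $n_i^2\le1+4\binom{n_i}2$.

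Theorem \ref{T3}(i), applied to $X'$, now gives
\[
 \tfrac12E(X)\ge-b_N+(\varepsilon^{-2}-C_0)\,S(X')+(K\varepsilon^2-C)\,z .
\]
Choose $K$ with $K\varepsilon^2>C$. Then $E\ge-2b_N$. Equality forces $z=0$, $S=0$ and $b=b_N$, so that $X$ is a sticky disc minimizer.

Conversely, a sticky disc minimizer lies on a copy of $\calL$. Its distances other than $1$ are at least $\sqrt3$, so its energy is $-2b_N$. The convergence of $\mu_N$ is the theorem of \cite{AFS} for the sticky disc.
\end{proof}

\section{Grain boundaries of negligible energy}

For a large integer $n$ put $\delta=\pi/(6n)$ and $M=M_n=\exp(n^{5/2})$. From now on angles are in radians.

\begin{proposition}\label{P2}
For all large $n$, all $\lambda\in[1,\sqrt2]$ and all $N\ge M^4$, there is an $N$-particle configuration with the following properties.
\begin{itemize}
\item[(a)] Each distance is either at least $3/2$ or lies in $[1-C/n,\ \lambda(1+C/n)]$.
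\item[(b)] At least $3N-(\gamma/\lambda+C/n)\sqrt N$ pairs are of the second kind.
\item[(c)] All but $M^2\sqrt N$ of these pairs have distance exactly $1$.
\end{itemize}
\end{proposition}

We build a nearly round polygon from grains, each aligned with its part of the surface. The boundaries between the grains are then refined repeatedly, so that the misorientation performs a random walk. The walk stops at $0$ or $\pi/3$, where the two lattices match. Each refinement creates new boundaries, but these are short enough for the process to converge.

The scheme is in the spirit of convex integration and of Kahane's martingale construction of singular measures \cite{Kah}. It uses only a pointwise bound on the strain. With a quadratic elastic energy, small angle boundaries instead obey the Read--Shockley law \cite{LL}.

\begin{proof}
\step1 \emph{Patterns and tiles.} A \emph{pattern} is a subdivision of a polygon into polygonal cells, each carrying a real-linear map $A$ of the plane. The particles in a cell will be the preimage of a translate of $\calL$ under $A$. Consider an interior edge with direction $\tau$, whose two cells carry $A$ and $A'$.
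\begin{itemize}
\item It is \emph{coherent} if $A\tau=\zeta A'\tau$ for some $\zeta$ with $\zeta^6=1$.
\item It is a \emph{wall of type} $j\in\{1,\dots,n-1\}$ if $A$ and $A'$ are multiplications by complex numbers whose ratio is $e^{2ij\delta}$ times a sixth root of unity.
\item Otherwise it is a \emph{crack}.
\end{itemize}
Types $0$ and $n$ would be coherent. Exchanging the two sides of a wall replaces $j$ by $n-j$. The \emph{weight} of a wall is its length times $\Phi(j)=j(n-j)$.

A pattern is \emph{$\sigma$-separated} if distinct vertices, and disjoint edges, are at distance at least $\sigma$, and edges with a common end make an angle of at least $1/(4n)$.

Given $\phi>0$ and $s\le1$, put $\ell=(s^{-1}-\cos\phi)/\sin\phi$. The \emph{tile} is the triangle with vertices $-1,1,i$, divided into the two lower pieces with vertices $\pm1,0,i\ell$ and the two upper pieces with vertices $\pm1,i\ell,i$. On the lower pieces define
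\[
 h(z)=-1+se^{-i\phi}(z+1)\quad\text{(left)},\qquad h(z)=1+se^{i\phi}(z-1)\quad\text{(right)}.
\]
By the choice of $\ell$, both formulas give $h(i\ell)=is(\ell\cos\phi-\sin\phi)$. On the upper pieces let $h$ be affine, take this value at $i\ell$, and fix $\pm1$ and $i$. Then $h$ is the identity on the two upper sides of the tile, and is continuous except across the \emph{slit} $[0,i\ell]$. We use two cases:
\begin{itemize}
\item[(I)] $\phi=2\delta$ and $(1+\delta^2)^{-1}\le s<1$, so that $\tan\delta\le\ell\le2\delta$;
\item[(II)] $\phi=\delta$ and $s=1$, so that $\ell=\tan(\delta/2)$.
\end{itemize}
In both cases $\nabla h=I+O(\delta)$, and all angles of the pieces are at least $1/(4n)$.

To \emph{insert} a tile into a cell with map $A$, place a similar copy with its base on an edge of the cell. Give its pieces the maps $A\nabla h$, with $h$ transported by the similarity. All new edges except the slit and the two halves of the base are coherent.

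We only insert tiles into cells where $A$ is a complex multiplication, and the lower pieces are again of this kind. The upper pieces are never changed afterwards. So \emph{the strain does not accumulate}: all maps below have positive determinant and singular values in $[(1-C\delta)/\lambda,\ 1+C\delta]$.

\step2 \emph{The initial pattern.} Let $\Pi$ be a regular $6n$-gon of area $\frac{\sqrt3}2N(1-n^{-2})$. Its perimeter is at most $(\gamma+C/n)\sqrt N$. Divide it into $6n$ sectors by joining the centre to the vertices. Put
\[
 m=\lceil\log\lambda/\log(1+\delta^2)\rceil\le Cn^2 .
\]
Use concentric copies of $\partial\Pi$ to cut off $m$ layers of thickness $M$. Number them $1,\dots,m$ outwards, and give the core the number $0$. For $\lambda=1$ there is only the core.

Let $\tau_k$ be the counterclockwise unit tangent of the $k$th side of $\Pi$. In sector $k$ and layer $j$, let $A$ be multiplication by $\lambda^{-j/m}\bar\tau_k$, and in the core by $\bar\tau_k$. The radial edges are walls of type $1$ or $n-1$.

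Along each edge between two layers, insert tiles of kind (I) on the inner side, end to end, with $s=\lambda^{-1/m}$ and base length $M/50$. Leave a length between $M/4$ and $M$ uncovered at each end. The lower pieces have the same modulus as the outer layer. So the bases and slits are walls, of types $\pm1$ and $\pm2$ modulo $n$.

The resulting pattern is $cM/n$-separated. Its cracks are the uncovered ends, of total length at most $Cn^3M\le\sqrt N/n$. Its total edge length is at most $Cn^2\sqrt N$, and its total weight is at most $Cn^3\sqrt N$.

\step3 \emph{Removing the walls.} On a segment of a wall of type $j$, insert a tile of kind (II) on one side and its mirror image on the other. Call the result a \emph{diamond}. The misorientation changes by $2\delta$ on one half of the segment and by $-2\delta$ on the other, so the halves have types $j+1$ and $j-1$. The two slits have type $\pm1$. Per unit length of the segment, the new weight is
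\begin{equation}\label{key}
 \tfrac12\bigl(\Phi(j-1)+\Phi(j+1)\bigr)+\ell\,\Phi(1)=\Phi(j)-1+(n-1)\tan\frac\pi{12n}\le\Phi(j)-\frac12 .
\end{equation}

A \emph{round} consists of the following. Given a $\sigma$-separated pattern, place diamonds with diagonal $\sigma/(200n)$ end to end on every wall, as many as fit at distance at least $\sigma/4$ from its ends. They cover at least a third of the wall. They stay away from all other edges, and from the diamonds on other walls, by more than their own diameter. The new pattern is $c\sigma/n^2$-separated.

Since $\Phi\le n^2/4$, it follows from \eqref{key} that a round multiplies the total weight by at most $1-2/(3n^2)$. It also follows that the edge length added is at most $C$ times the weight lost.

Perform $\lceil10n^2\log n\rceil$ rounds. For large $n$ the final pattern has these properties.
\begin{itemize}
\item Its walls and cracks have total length at most $2\sqrt N/n$.
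\item Its total edge length is at most $Cn^3\sqrt N$.
\item It is $n^6$-separated, because $M\exp(-Cn^2\log^2n)\ge n^6$.
\item All tiles lie within distance $M$ of the radial edges or of the edges between layers.
\end{itemize}
In particular it has at most $C\sqrt N/n^3$ vertices.

\step4 \emph{Placing the particles.} Discard the discs of radius $100n^2$ around all vertices, and the $2$-neighbourhoods of all walls and cracks. By separation, a disc of radius $5$ centred in the remaining region meets the $n$-neighbourhood of at most one edge.

On each cell choose an affine map $g$ with linear part $A$. Along a coherent edge $e$, the maps $g,g'$ of the two cells satisfy $g-\zeta g'=v+\xi$, with constants $v\in\calL$ and $|\xi|\le1$. Add
\[
 \zeta^{-1}\xi\,\bigl(1-\dist(\cdot,e)/n\bigr)_+
\]
to $g'$. These corrections have disjoint supports in the remaining region, and change the gradients by at most $1/n$. Now $\zeta g'+v$ continues $g$ across $e$, and it has the same preimage of $\calL$ as $g'$.

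Let $X'$ be the set of points of the remaining region which the corrected maps send into $\calL$. Near each of its points, $X'$ is part of the preimage of $\calL$ under a continuous map of the plane which is affine on parallel strips. All pieces of this map have positive determinant, so it is a homeomorphism. By the bounds on the singular values, its inverse multiplies distances by factors in $[1-C/n,\ \lambda(1+C/n)]$. This proves (a) for $X'$, and shows that each particle has at most six neighbours.

A particle has six neighbours unless it is near a discarded set or near $\partial\Pi$. The discarded sets account for at most
\[
 C\,\frac{\sqrt N}n+Cn^2\,\frac{\sqrt N}{n^3}
\]
missing bonds. Each side of $\Pi$ is parallel to a lattice row of spacing $\lambda$, and the particles in the last row miss two bonds each. Since $Q$ is half the sum of the numbers of missing bonds,
\[
 Q(X')\le\Per(\Pi)/\lambda+C\sqrt N/n\le(\gamma/\lambda+C/n)\sqrt N .
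\]

Outside a neighbourhood of the radial edges and the layers, of area at most $Cn^2M\sqrt N$, the set $X'$ coincides in each sector with a congruent copy of $\calL$. This gives (c). It also gives $\#X'=N(1-n^{-2})+O(n^2M\sqrt N)$, and hence $0\le N-\#X'\le2N/n^2$. Add the missing particles far away, as a sticky disc minimizer. This increases $Q$ by at most $C\sqrt N/n$ and completes the proof.
\end{proof}

\section{Emergence of the disc}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Take $(a,a')=(1,\lambda)$. The largest angle of each triangle lies in $[\pi/3,\pi/2)$, so its area is at least $\sqrt3/4$. As in \cite{LS}, we combine \eqref{counts} with the isoperimetric inequality:
\[
 \lambda Q\ge\Per(\Omega)\ge(4\pi|U|)^{1/2}\ge\gamma\,(N-Q)_+^{1/2}.
\]
Thus $Q\ge(\gamma/\lambda-o(1))\sqrt N$.

For the converse, fix a large $n$. Apply Proposition \ref{P2} with $\lambda(1-C/n)/(1+C/n)$ in place of $\lambda$, and dilate by $(1-C/n)^{-1}$. Let $N\to\infty$ and then $n\to\infty$.
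\end{proof}

The following lemma is a variant of the constant density theorem in \cite{AFS}.

\begin{lemma}\label{L4}
Let $V$ be lower semicontinuous and satisfy {\rm(H1)--(H3)}. Along any sequence of configurations with $E\le-6N+O(\sqrt N)$, we have $|U|=(\frac{\sqrt3}2+o(1))N$, and $\mu_N-\frac2{\sqrt3}\chi_{U/\sqrt N}$ converges weak* to $0$.
\end{lemma}

\begin{proof}
By \eqref{split}, $Q+W=O(\sqrt N)$. Fix a small $\eta>0$. Since $\inf_{|r-1|\ge\eta}V(r)>-1$, all but $O(\sqrt N)$ bonds have length within $\eta$ of $1$. By \eqref{counts}, all but $O(\sqrt N)$ particles are surrounded by six triangles of area $\sqrt3/4+O(\eta)$. All but $O(\sqrt N)$ triangles have three such vertices.

Spread one sixth of the mass of each such particle uniformly over each of its triangles. This moves mass by a bounded distance, and produces the density $2/\sqrt3+O(\eta)$ on $U$, up to an error of total mass $O(\sqrt N)$. Rescale, let $N\to\infty$, and then let $\eta\to0$.
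\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Given $N$, choose $n$ with $M_n^4\le N<M_{n+1}^4$. Take the configuration of Proposition \ref{P2} with $\lambda=1$, and dilate it by $(1+C/n)^{-1}$. All bond lengths now lie in $[1-2C/n,1]$, and all other distances exceed $\beta$. For some $c'>0$ depending on $V$,
\[
 W\le3N\exp(-c'n^3)\le3\exp\bigl(4(n+1)^{5/2}-c'n^3\bigr)\to0 .
\]
By \eqref{split}, minimizers therefore satisfy $Q+W\le(\gamma+o(1))\sqrt N$.

On the other hand, each bond has length $r\le1+(V(r)+1)$. By \eqref{counts}, the isoperimetric inequality and Lemma \ref{L4},
\[
 Q+W\ge\Per(\Omega)\ge(4\pi|\Omega|)^{1/2}\ge(4\pi|U|)^{1/2}=(\gamma+o(1))\sqrt N .
\]
This proves the energy asymptotics. It also shows that $|\Omega\setminus U|=o(N)$, and that the area and perimeter of $\Omega/\sqrt N$ tend to those of $D$. By the stability of the isoperimetric inequality \cite{FMP}, sets with this property converge to $D$ in $L^1$ after translation. Lemma \ref{L4} now gives the convergence of $\mu_N$.

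(ii) Fix $n$ so large that $C/n\le\eta$ and
\[
 \gamma':=\gamma+\frac{C+1}n<\frac{\sqrt{12}}{1.04},
\]
with $C$ from Proposition \ref{P2}. This is possible because $1.04\,\gamma<\sqrt{12}$. Put $\omega=1/(nM_n^2)$. By property (c), the configuration of Proposition \ref{P2} with $\lambda=1$ has $W\le\sqrt N/n$. So for all $N\ge M_n^4$, minimizers satisfy $Q+W\le\gamma'\sqrt N$. Subsets of $\calL$ have $Q\ge\sqrt{12N-3}$, and hence are not minimizers for large $N$.

Finally, suppose that $\mu_N$ converged to $\frac2{\sqrt3}\chi_H$ along a sequence of minimizers. By Lemma \ref{L4}, $H\cap(\Omega/\sqrt N)$ would converge to $H$ in $L^1$. Perimeter is lower semicontinuous, and does not increase on intersecting with a convex set. By \eqref{counts} we would obtain
\[
 \sqrt{12}=\Per(H)\le\liminf\frac{\Per(\Omega)}{\sqrt N}\le\liminf\frac{\beta Q}{\sqrt N}\le1.04\,\gamma'<\sqrt{12},
\]
a contradiction.
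\end{proof}

\end{document}
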